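# First Fit and Best Fit have linear waste on every skewed uniform distribution

Claude

*Autonomous unpublished manuscript*

## Abstract

Experiments going back to 1983 suggest that First Fit and Best Fit waste a constant fraction of their bin space when item sizes are independent and uniform on $(0,u]$, for every $u<1$. This was proved only for Best Fit with $u\in[0.66,2/3)$. We prove it for both algorithms and every $u\in(0,1)$, and for all nearby distributions.

The main tool is a local equilibrium lemma. On most short stretches of any input, both algorithms have a threshold structure resembling the one that Dósa and Epstein used to analyse Nash equilibria of selfish bin packing.

The same lemma shows that the random-order ratio of both algorithms is at most $4/3$. The previous bounds were $3/2-\varepsilon$ for Best Fit and $1.7$ for First Fit.

## 1. Introduction

Items with sizes in $(0,1]$ arrive one at a time and are packed into unit bins. First Fit (FF) uses the earliest bin in which the item fits. Best Fit (BF) uses the fullest such bin, with ties broken by a fixed rule. Both open a bin only when the item fits nowhere. The *gap* of a bin is one minus its load, and the *waste* of a packing is the sum of its gaps.

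### 1.1 The linear waste conjecture

Let $U(0,u]$ be the uniform distribution on $(0,u]$, and let $U\{j,k\}$ be uniform on $\{1/k,\dots,j/k\}$. For $n$ independent items from $U(0,u]$, the optimal packing has expected waste $o(n)$; see [14]. For $u=1$ the same holds for FF and BF [4, 16].

For the *skewed* distributions, those with $u<1$, experiments led to the conjecture that FF and BF have expected waste $\Theta(n)$ [3, 6, 14]. The best previous results I know are the following.

- No online algorithm has expected waste $o(\sqrt n)$ on $U(0,u]$ [5].
- BF has linear waste on $U\{8,11\}$ and $U\{9,12\}$, by a computer-assisted proof of Coffman, Johnson, Shor and Weber [7].
- Kenyon and Mitzenmacher [14] proved that BF has linear waste on $U(0,u]$ for $u\in[0.66,2/3)$. They proved the same for $U\{j,k\}$ with $j/k$ in that range and $k$ large.

For FF, I know of no $u$ for which linear waste had been proved. (The bounded waste result of [4] for $u\le1/2$ concerns the offline algorithm First Fit Decreasing.)

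**Theorem 1.** For every $u\in(0,1)$ there is $c>0$ with the following property. Let $\mu$ be a distribution on $(0,1]$ whose distribution function is everywhere within $c$ of that of $U(0,u]$. Then on $n\ge 1/c$ independent items from $\mu$, both FF and BF have expected waste at least $cn$.

Taking $\mu=U(0,u]$ proves the conjecture. In particular, the expected asymptotic performance ratio of both algorithms exceeds 1 for every $u<1$.

The distribution functions of $U\{j,k\}$ and $U(0,j/k]$ differ by at most $1/j$. Compactness of $[\varepsilon,1-\varepsilon]$ therefore gives a discrete version.

**Corollary.** For every $\varepsilon>0$ there are $c>0$ and $k_0$ such that FF and BF have expected waste at least $cn$ on $U\{j,k\}$ whenever $k\ge k_0$, $\varepsilon\le j/k\le1-\varepsilon$ and $n\ge1/c$.

Some restriction on $j/k$ is necessary, since both algorithms have bounded expected waste on $U\{1,k\}$ and on $U\{k-2,k\}$ [1, 15].

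### 1.2 Random order

Let $I_\pi$ be the list $I$ in uniformly random order. The *random-order ratio* of an algorithm $A$ is
$$\limsup_{m\to\infty}\ \sup_{\mathrm{OPT}(I)=m}\ \mathbb E[A(I_\pi)]/m .$$

For BF, Kenyon [13] proved the upper bound $3/2$. Hebbar, Khan and Sreenivas [11] improved it to $3/2-\varepsilon$ for a very small constant $\varepsilon$. For sizes in $(1/4,1/2]$, Ayyadevara et al. [2] obtained $1.49107$. The best lower bound is $1.1558\ldots$, due to Epstein and Levin [10]. For FF, I know of no upper bound below the worst-case ratio $1.7$ [12].

**Theorem 2.** The random-order ratios of FF and BF are at most $4/3$. On lists whose sizes all exceed $1/4$, they are at most $9/7$.

### 1.3 The idea and related work

Dósa and Epstein [9] show that every Nash equilibrium of their bin packing game is an output of FF. Their analysis of unit-weight equilibria rests on a threshold property [9, Lemma 4.2]: in a class of bins, one number bounds the item sizes from below and, with one exception, the gaps from above. They then use weights adapted to the packing being analysed.

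We prove an approximate local converse. In most short time windows, the bins opened by FF or BF have such a threshold, with boundedly many exceptions. Both theorems then use weights adapted to this threshold.

Several ideas are borrowed. Weight functions go back to [12]. That linear waste comes from an excess of very small gaps is the mechanism in [7, 14]. The parameter choice in Section 2 is the usual monotonicity argument from regularity lemmas. In Section 4, inequality (9) and the sampling lemma follow Kenyon [13], and we average a potential change over the bins of an optimal packing as in [8].

## 2. Local equilibrium

Fix one of the two algorithms. For BF, call every gap *visible*. For FF, call the gap of a bin *visible* if it exceeds the gaps of all earlier bins.

Under either algorithm, an item $x$ goes into a bin whose gap is the smallest visible gap that is at least $x$. Denote this gap by $G(x)$. If there is none, then $x$ opens a bin and we put $G(x)=1$. Thus $G$ is nondecreasing, and
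$$x\le x'\le G(x)\quad\Longrightarrow\quad G(x')=G(x).\tag{1}$$

Fix $\tau\ge0$. Items of size at most $\tau$ are *tiny*, and the others are *main*. Let the main items be $X_1,\dots,X_n$ in order of arrival. *Time* $t<n$ is the moment just before $X_{t+1}$ arrives, and time $n$ is the end of the input.

Let $g_t(k)$ be the maximum of $\tau$ and the $k$-th largest gap at time $t$. If there are fewer than $k$ bins, put $g_t(k)=\tau$. Let $\nu$ be a deterministic measure on $(0,1]$ of mass at most 1, and set
$$F(x)=x+\nu((0,x])\quad(x\ge0),\qquad h_t(k)=F(g_t(k))\in[0,2].$$
For Theorem 1 we only need $\tau=0$ and $\nu=0$. In that case there are no tiny items and $h=g$.

Consider any sequence of random inputs, each with a fixed number $n$ of main items, where $n\to\infty$. The measure $\nu$ may vary along the sequence. By a diagonal argument, pass to a subsequence on which
$$a_k=\lim\frac1n\sum_{t=0}^{n}\mathbb E\,h_t(k)$$
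exists for every $k\ge1$. The numbers $a_k$ are nonincreasing and nonnegative, so
$$\varepsilon_k:=a_k-\inf_i a_i\ \downarrow\ 0 .$$

All $o(1)$ terms refer to this subsequence, with all other parameters fixed. For a fixed integer $\ell\ge1$, let $s$ be uniform on $\{0,\dots,n-\ell\}$ and independent of the input. Probabilities and expectations include the choice of $s$.

**Lemma 1.** For fixed $k,k'\ge1$ and $0\le r\le\ell$,
$$\mathbb E\,|h_{s+r}(k')-h_s(k)|\le\varepsilon_k+\varepsilon_{k'}+o(1).$$

*Proof.* We first show that $g_{t+r}(k+r+1)\le g_t(k)$.

Suppose a tiny item opens a bin between times $t$ and $t+r$. Just after the last such opening, at most one gap exceeds $\tau$. At most $r$ further bins are opened by time $t+r$, so the left side equals $\tau$. If no tiny item opens a bin, at most $r$ bins are opened, and the claim holds because gaps never increase.

Put $k''=k+k'+r+1$. Then $h_{s+r}(k'')$ is at most both $h_{s+r}(k')$ and $h_s(k)$. Hence
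$$|h_{s+r}(k')-h_s(k)|\le h_{s+r}(k')+h_s(k)-2h_{s+r}(k'').$$
The expectation of the right side tends to $a_{k'}+a_k-2a_{k''}\le\varepsilon_k+\varepsilon_{k'}$. ∎

The *window* is the period from time $s$ to time $s+\ell$. Bins opened in it are *new*, and earlier bins are *old*. Let $N$ be the number of new bins. Given $\delta>0$ and an integer $K\ge1$, define
$$\alpha=\min\{x\ge0:F(x)\ge h_s(K)-\delta\},\qquad \beta=\min\{x\ge0:F(x)\ge h_s(K)+\delta\}.$$
These thresholds are determined at time $s$. Since $F$ is strictly increasing and right-continuous,
$$\alpha\le g_s(K)<\beta,\qquad (\beta-\alpha)+\nu((\alpha,\beta))\le2\delta.\tag{2}$$

Call a bin *live* while its gap is at least $\beta$. By (2), fewer than $K$ bins are live at time $s$. Call the window *stable* if
$$g_{s+\ell}(K)<\beta\quad\text{and}\quad g_{s+\ell}(K+\ell+1)\ge\alpha .$$

**Lemma 2 (local equilibrium).** The window is unstable with probability at most $4\varepsilon_K/\delta+o(1)$. In a stable window:

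(a) fewer than $K$ bins are live at the end;

(b) if $\alpha>\tau$, no item of size at most $\alpha$ opens a bin or is put into a live new bin.

*Proof.* If the window is unstable, then $h_{s+\ell}(K)$ or $h_{s+\ell}(K+\ell+1)$ differs from $h_s(K)$ by at least $\delta$. Lemma 1 and Markov's inequality give the probability bound. Part (a) is immediate.

For (b), at least $K+\ell+1\ge\ell+2$ bins end with gap at least $\alpha>\tau$. As in the proof of Lemma 1, it follows that no tiny item opened a bin in the window. So $N\le\ell$, and at least $K$ old bins end with gap at least $\alpha$.

One of these old bins was not live at time $s$, so its gap lies in $[\alpha,\beta)$ throughout the window. Every item of size at most $\alpha$ fits into it. FF therefore puts such an item into an old bin, and BF puts it into a bin with gap below $\beta$. ∎

The bound $4\varepsilon_K/\delta$ does not depend on $\ell$, so we may take $\ell$ much larger than $K$. If there are no tiny items, the conclusion of (b) also holds for $\alpha\le\tau$, vacuously.

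## 3. Proof of Theorem 1

Fix $u\in(0,1)$ and suppose the theorem fails. Then for one of the algorithms there is a sequence of pairs $(\mu,n)$ such that:

- $n\to\infty$;
- the distribution function of $\mu$ tends uniformly to that of $U(0,u]$;
- the expected waste is $o(n)$.

Apply Section 2 with $\tau=0$ and $\nu=0$. Then $\alpha=\max(0,g_s(K)-\delta)<1$.

Uniformly over functions $f$ with a fixed bound on their total variation,
$$\int f\,d\mu=\frac1u\int_0^u f(x)\,dx+o(1).\tag{3}$$
Since $u<1$, all subintervals of $(0,u]$ of a fixed positive length eventually have probability at least that length.

We first show that sublinear waste allows at most one *isolated* visible gap on average. We then show that gaps are created just above $\alpha$ at a positive density. A gap at distance $d$ above $\alpha$ is used at rate only $O(d)$, so each scale $d$ contributes a constant to the average number of isolated gaps. Summing over many scales gives a contradiction.

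### 3.1 Sublinear waste allows few isolated gaps

Fix $\eta\in(0,u)$. A visible gap $z\in(\eta,u]$ is *isolated* if no visible gap lies in $(z-\eta,z)$. Let $J_t\le1/\eta$ be the number of distinct isolated gaps at time $t$.

**Lemma 3.** For every fixed $\eta$, we have $\frac1n\sum_{t<n}\mathbb E J_t\le1+o(1)$.

*Proof.* Let $\Phi_t$ be the sum, over bins at time $t$, of those gaps that are at most $\eta$.

If $z$ is isolated, an item $x\in(z-\eta,z]$ goes into a bin with gap $z$ and increases $\Phi$ by $z-x$. These intervals are disjoint for distinct $z$. An item $x$ can decrease $\Phi$ only if $x\le\eta$, and then only by $x$. By (3),
$$\mathbb E[\Phi_{t+1}-\Phi_t\mid X_1,\dots,X_t]\ge(J_t-1)\frac{\eta^2}{2u}-o(1).$$
Sum over $t$. Since $\Phi_n$ is at most the waste, $\mathbb E\Phi_n=o(n)$, and the lemma follows. ∎

### 3.2 The threshold is often reachable

Write $x^+=\max(x,0)$. Taking the minimum over integers $m$, define
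$$\sigma=\min_{0\le m\le2/u}\left[\frac{u^2}{2}-\frac1{m+1}\Big(u-\frac1{m+2}\Big)^+\right].$$
Each bracket equals either $u^2/2$ or
$$\frac12\Big(u-\frac1{m+1}\Big)^2+\frac{m}{2(m+1)^2(m+2)} .$$
The latter vanishes only for $m=0$ and $u=1$. So $0<\sigma\le u^2/2$. This is the essential use of $u<1$. Put $\kappa=\sigma/10$.

Call $\alpha$ *reachable* if some integer $m\ge1$ satisfies
$$\alpha+\kappa\le\frac{1-\alpha}{m}\le u-\kappa.\tag{4}$$
Let $\mathcal R$ be the event that $\alpha$ is reachable. It is determined at time $s$.

**Lemma 4.** If $2\delta\le\kappa$, then $\mathbb P(\mathcal R)\ge7\kappa-4\varepsilon_K/\delta-K/\ell-o(1)$.

*Proof.* Suppose $\alpha$ is not reachable, and let $m=\lfloor(1-\alpha)/(\alpha+\kappa)\rfloor$. From $(m+1)(\alpha+\kappa)>1-\alpha$ we get $\alpha>\frac1{m+2}-\kappa$. If $m\ge1$, the failure of (4) gives $(1-\alpha)/m>u-\kappa$. So $m\le2/u$ in all cases.

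Define the weight
$$w(x)=\frac{\mathbf 1[x>\alpha]}{m+1}+\mathbf 1[x>u-2\kappa].$$
By the definition of $\sigma$,
$$\int_0^u w\le\frac1{m+1}\Big(u-\frac1{m+2}\Big)^++3\kappa\le\frac{u^2}2-7\kappa .$$

We claim that in a stable window, every new bin that is not live at the end has weight at least 1. Consider its opening item and the items it receives while live. By Lemma 2(b), they all exceed $\alpha$. If $m=0$, or if one of them exceeds $u-2\kappa$, the claim holds. Otherwise, any $m$ or fewer of them have total size at most
$$m(u-2\kappa)<1-\alpha-\kappa\le1-\beta ,$$
which leaves the bin live. So there are at least $m+1$ of them, and the claim holds again.

By Lemma 2(a), it follows that
$$N\le \ell\,\mathbf 1_{\mathcal R}+\ell\,\mathbf 1_{\rm unstable}+K+\mathbf 1_{\mathcal R^c}\sum_{t=s+1}^{s+\ell}w(X_t).$$
The function $w$ is determined at time $s$. By (3), the last term has expectation at most $\ell(u/2-7\kappa)+o(1)$.

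On the other hand, the total number of bins is at least the total size of the items. Every step except the first and last $\ell$ lies in exactly $\ell$ of the possible windows. Hence $\mathbb EN\ge\ell u/2-o(1)$. Compare the two bounds and use Lemma 2. ∎

### 3.3 Creating gaps just above the threshold

Put $\theta=\kappa^2/8$, choose $K_0$ with $\varepsilon_{K_0}\le\kappa^2/8$, and set
$$T=\lceil(2K_0+1)/\kappa\rceil,\qquad p=\theta^T .$$
These constants do not depend on $\delta$, $K$ or $\ell$.

A bin *enters* an interval at the first step after which its gap lies in that interval. Each bin enters a given interval at most once.

**Lemma 5.** Fix $d\in(0,\theta/2]$. The following holds for all large $n$ in the sequence. Condition on $s$ and on the history up to a time $t$ with $s\le t\le n-T$. Suppose $\alpha$ is reachable and $g_t(K_0)\le\alpha+\kappa/2$. Then with probability at least $pd$, some bin enters $(\alpha+d,\alpha+2d]$ within the next $T$ steps.

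*Proof.* Take $m$ as in (4) and let $y=(1-\alpha)/m$. Then $m\le1/\kappa$, so $m\theta\le\kappa/8$. We prescribe, adaptively, a subinterval of $(0,u]$ for each coming item.

First prescribe $(y-2\theta,y-\theta]$ until an item opens a bin $b$. These items exceed $\alpha+\kappa/2$. Fewer than $K_0$ existing bins can take such items, and each can take at most $2/\kappa$ of them. So this phase lasts at most $2K_0/\kappa$ steps. Afterwards, every bin other than $b$ has gap below $y-\theta$.

*Case $m=1$.* The gap of $b$ is below $\alpha+2\theta<y-\theta$. Prescribe $[y-2d,y-d)$ for the next item. It fits nowhere, so it opens a bin with gap in $(\alpha+d,\alpha+2d]$.

*Case $m\ge2$.* Prescribe $(y-\theta,y]$ for the next $m-2$ items. They fit into $b$ and nowhere else. The gap $z$ of $b$ then satisfies
$$\alpha+y+\theta\le z<\alpha+y+m\theta .$$
Prescribe $[z-\alpha-2d,\ z-\alpha-d)\subset[y,u)$ for the next item. It goes into $b$ and leaves a gap in $(\alpha+d,\alpha+2d]$.

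At most $T$ intervals are prescribed. The last has length $d$, and the others have length $\theta$. By the remark after (3), all prescriptions are met with probability at least $\theta^Td$. ∎

### 3.4 Many isolated gaps

Choose the remaining parameters in this order:

1. $L=\lceil4T/(u\kappa p)\rceil$ and $\delta=\theta/(2\cdot4^L)$;
2. $K\ge K_0$, and then $\ell\ge2T$, so large that $\xi:=4\varepsilon_K/\delta+2K/\ell\le\kappa p\delta/T$;
3. $\eta=\delta/(K+\ell)$.

For $j=1,\dots,L$, put $d_j=4^j\delta\le\theta/2$ and
$$B_j=(\alpha+d_j,\ \alpha+2d_j],\qquad B_j^+=(\alpha+d_j/2,\ \alpha+2d_j].$$
The intervals $B_j^+$ are disjoint. By (2) they lie above $\beta$, and on $\mathcal R$ they lie below $u$. Define:

- $C_j$, the number of entries into $B_j$ during the window;
- $Y_j$, the number of times $t\in\{s,\dots,s+\ell-1\}$ at which $B_j$ contains a visible gap;
- $H_j$, the number of those times at which also $X_{t+1}\in(\alpha,\alpha+2d_j]$.

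**Many bins enter $B_j$.** Since $\xi\le\kappa$, Lemma 4 gives $\mathbb P(\mathcal R)\ge6\kappa-o(1)$. Also $\alpha\ge g_s(K)-\kappa/4$. So for each $r\le\ell$, Lemma 1 and Markov's inequality give
$$\mathbb P\big(g_{s+r}(K_0)>\alpha+\kappa/2\big)\le\frac{8\varepsilon_{K_0}}{\kappa}+o(1)\le\kappa+o(1).$$

Thus at each of the times $s,\dots,s+\ell-T$, the hypotheses of Lemma 5 hold with probability at least $5\kappa-o(1)$. There are at least $\ell/2$ such times. Any one entry occurs within the next $T$ steps of at most $T$ of them. Hence
$$\mathbb E[\mathbf 1_{\mathcal R}C_j]\ge\frac{2\kappa p\,d_j\,\ell}{T}-o(1).\tag{5}$$

**Most of these bins are used again.** Suppose the window is stable. An old bin that enters $B_j$ was live at time $s$, and there are fewer than $K$ such bins. A new bin that enters $B_j$ and receives no further item in the window is live at the end, and again there are fewer than $K$ such bins.

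Every other bin that enters $B_j$ is new and receives an item while its gap is in $B_j$. That gap is then visible, and the item exceeds $\alpha$ by Lemma 2(b). So this step is counted by $H_j$. In every window, therefore,
$$C_j\le H_j+2K+\ell\,\mathbf 1_{\rm unstable}.$$
By (5), Lemma 2 and the choice of $\xi$,
$$\mathbb E[\mathbf 1_{\mathcal R}H_j]\ge\frac{2\kappa p\,d_j\,\ell}{T}-\xi\ell-o(1)\ge\frac{\kappa p\,d_j\,\ell}{T}-o(1).\tag{6}$$

The item $X_{t+1}$ is independent of the past. So (3) gives
$$\mathbb E[\mathbf 1_{\mathcal R}H_j]\le\frac{2d_j}{u}\,\mathbb E[\mathbf 1_{\mathcal R}Y_j]+o(1).$$
Combining this with (6), the scale $d_j$ cancels:
$$\mathbb E[\mathbf 1_{\mathcal R}Y_j]\ge\frac{u\kappa p}{2T}\,\ell-o(1).\tag{7}$$

**Each scale gives an isolated gap.** Suppose $\mathcal R$ holds and $B_j$ contains a visible gap at some time in the window. Starting from this gap, repeatedly move to a smaller visible gap at distance less than $\eta$, as long as this is possible.

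Any $K+\ell$ moves descend by less than $\delta$, so they stay in $B_j^+$ and visit only gaps of live bins. But fewer than $K+\ell$ bins are live at any time in the window. So the walk stops in $B_j^+\subset(\eta,u]$, at an isolated gap.

Since the $B_j^+$ are disjoint, (7) and the choice of $L$ yield
$$\mathbb E\sum_{t=s}^{s+\ell-1}J_t\ \ge\ \sum_{j=1}^L\mathbb E[\mathbf 1_{\mathcal R}Y_j]\ \ge\ 2\ell-o(1).\tag{8}$$
By Lemma 3, the left side is at most $\ell+o(1)$. This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 Weights that depend on the current packing

**Lemma 6.** For each $\beta>1/4$ there is a nondecreasing function $V:[0,1]\to[0,1]$, with $V(1)=1$ and $V(z)=0$ for $z<\min(\beta,1)$, that has the following property. For any current packing, put
$$w(x)=V(G(x))-V(G(x)-x)\ge0 .$$
Then every set of items of size at least $\beta$ that fits into one bin has total weight at most $9/7$.

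*Proof.* A single item has weight at most 1, so we consider sets of two or three items.

If $\beta>1/3$, let $V=1/2$ on $[\beta,1)$. Only pairs occur. Each item $x$ of a pair satisfies $1-x\ge\beta$, so $w(x)\le1/2$.

Now let $1/4<\beta\le1/3$. Put $b_1=1-2\beta$ and $b_2=(1+\beta)/2$, so that $\beta\le b_1<1/2<b_2<1$. We measure $V$ and $w$ in units of $1/28$, so the required bound is 36. Define $V$ as follows.

| $z$ | $[0,\beta)$ | $[\beta,b_1)$ | $[b_1,b_2)$ | $[b_2,1)$ | $1$ |
|---|---|---|---|---|---|
| $V(z)$ | 0 | 9 | 12 | 18 | 28 |

*Three items $x\le y\le z$.* Here $z\le b_1$ and $y\le(1-\beta)/2=1-b_2=b_2-\beta$. An item with $G<b_1$ has weight at most 9. By (1), all of the three items that have $G\ge b_1$ have the same value $G=\gamma$. If there is no such item, the total is at most 27. Otherwise the weights of $(x,y,z)$ are bounded as follows.

- If $\gamma<b_2$, they are at most $(12,12,12)$.
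- If $b_2\le\gamma<1$, they are at most $(9,9,18)$, because $\gamma-y\ge\beta$.
- If $\gamma=1$, they are at most $(10,10,16)$, because $1-y\ge b_2$ and $1-z>b_1$.

*Two items $x\le y$.* Since $1-y\ge\beta$, we have $w(y)\le19$. So we may assume $w(x)>16$. If $G(x)=1$ then $w(x)\le16$, because $1-x\ge1/2$. It follows that $G(x)\in[b_2,1)$, $G(x)-x<\beta$ and $w(x)=18$.

Then $x>b_2-\beta=1-b_2$, so $y<b_2\le G(x)$. By (1), $G(y)=G(x)<1$, and hence $w(y)\le18$. ∎

### 4.2 Sampling estimates

Let $\tau=1/4$. Consider any stretch of input with total size $v$ and $r$ main items. Then
$$\text{the stretch opens at most }\tfrac43v+r+1\text{ bins.}\tag{9}$$
Indeed, when a tiny item opens a bin for the last time in the stretch, all bins opened earlier in the stretch have load above $3/4$. After that, only main items open bins.

Take a sequence of lists with $\mathrm{OPT}\to\infty$ along which $\mathbb E[A]/\mathrm{OPT}$ tends to the ratio we wish to bound. If the number $n$ of main items is bounded along a subsequence, then (9) gives the bound $4/3$. This case cannot arise when all items are main. So assume $n\to\infty$.

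Put $q=\mathrm{OPT}/n\ge1/3$. Apply Section 2 with $\nu$ the empirical distribution of the main sizes. Let $v$ be the total size of the items in the window.

For $t<n$, let $Q_t$ be the set of items that have not arrived at time $t$, and let $M_t$ be the main items among them. Put
$$\lambda_t=\frac{\max\{\mathrm{size}(Q_t),\ \mathrm{OPT}(M_t)\}}{n-t},\qquad \Delta_t=\sup_{\text{intervals }B}\left|\frac{|M_t\cap B|}{n-t}-\nu(B)\right| .$$

**Lemma 7.** We have $\mathbb E v^2\le(6\ell q)^2$, and
$$\frac1n\sum_{t<n}\mathbb E(\lambda_t-q)^+=o(q),\qquad \frac1n\sum_{t<n}\mathbb E\Delta_t=o(1).$$

*Proof.* The main items divide the input into $n+1$ slots. A given tiny item lies in a given set of $i$ slots with probability $\frac{i}{n+1}$. Two given tiny items both do so with probability $\frac{i(i+1)}{(n+1)(n+2)}$. The total size of all items is at most $nq$.

Taking $i=1$, the total size in one slot has second moment at most $q+2q^2\le5q^2$. The window consists of $\ell$ main items and $\ell$ slots. So $\|v\|_2\le\ell(1+\sqrt5\,q)\le6\ell q$.

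Taking $i=n-t$, the indicators that two distinct tiny items lie in $Q_t$ have covariance at most $1/n$. So the tiny part of $\mathrm{size}(Q_t)$ has variance at most $nq+nq^2$. The main part is a sample without replacement and has variance at most $n$. Hence $\mathrm{size}(Q_t)$ has mean at most $(n-t)q$ and standard deviation $O(q\sqrt n)$.

Next, fix an optimal packing of the main items. It has at most $\min(n,\mathrm{OPT})$ bins, each with at most three items. Keep each bin independently with probability $(n-t)/n$. Apply Hoeffding's inequality [17], for independent variables and for sampling without replacement, and take a union bound. For some integer $D=O(\sqrt{n\log n})$, with probability at least $1-1/n$, all the following counts are within $D$ of their means:

- the number of kept bins;
- for each $x$, the number of kept items of size at least $x$;
- for each $x$, the number of items of $M_t$ of size at least $x$.

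The last two counts have the same mean. On this event, give the $2D$ largest items of $M_t$ their own bins. The remaining items of $M_t$ can replace distinct kept items that are at least as large. So $\mathrm{OPT}(M_t)\le(n-t)q+3D$. Also $\Delta_t\le2D/(n-t)$. Outside the event, use $\mathrm{OPT}(M_t)\le n$ and $\Delta_t\le1$.

Thus both $\mathbb E(\lambda_t-q)^+/q$ and $\mathbb E\Delta_t$ are $O(\sqrt{n\log n}/(n-t))$. Averaging over $t$ finishes the proof. ∎

### 4.3 Counting bins

By (9), the expected number of bins opened before time $\ell$ or after time $n-\ell$ is $O(\ell q)=o(\mathrm{OPT})$. Every other opening lies in exactly $\ell$ of the at most $n$ possible windows. Hence
$$\frac{\mathbb E[A]}{\mathrm{OPT}}\le\frac{\mathbb EN}{\ell q}+o(1).\tag{10}$$

Let $\delta<1/8$. Call the window *low* if $\alpha\le1/4$, and *high* otherwise. This is determined at time $s$.

**Stable low windows.** Here $\beta\le1/4+2\delta$. By Lemma 2(a),
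$$N\le K+\frac{v}{3/4-2\delta}.$$
Given the history at time $s$, each item of $Q_s$ lies in the window with probability $\ell/(n-s)$. So Lemma 7 gives
$$\mathbb E[\mathbf 1_{\rm low}\,v]\le\ell\,\mathbb E[\mathbf 1_{\rm low}\lambda_s]\le\ell q\,\mathbb P({\rm low})+o(q).$$

**Stable high windows.** Take $V$ from Lemma 6. Let $w_t$ be the weight function for the packing at time $t$, redefined to be zero on sizes below $\beta$.

Charge each item put into a new bin the decrease it causes in $V(\text{gap})$, where an empty bin has gap 1. A new bin that is not live at the end collects total charge 1. The charges are bounded as follows.

- An item of size at most $\alpha$ is charged nothing, by Lemma 2(b).
- An item of size in $(\alpha,\beta)$ is main and is charged at most 1.
- An item of size at least $\beta$ is some $X_{t+1}$ and is charged at most $w_t(X_{t+1})$.

Therefore
$$N\le K+\sum_{t=s}^{s+\ell-1}\Big(w_t(X_{t+1})+\mathbf 1[\alpha<X_{t+1}<\beta]\Big).$$

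Given the history at time $t$, the item $X_{t+1}$ is uniform in $M_t$. Apply Lemma 6 to each bin of an optimal packing of $M_t$. This shows that the conditional mean of $w_t(X_{t+1})$ is at most $\frac97\lambda_t$. By (2), the conditional mean of the indicator is at most $2\delta+\Delta_t$. So the sum, multiplied by $\mathbf 1_{\rm high}$, has expectation at most
$$\tfrac97\,\ell q\,\mathbb P({\rm high})+2\delta\ell+o(q).$$

**Unstable windows.** By (9) and Lemma 7, $\|N\|_2\le8\ell q+\ell+1\le14\ell q$. The Cauchy–Schwarz inequality and Lemma 2 give
$$\mathbb E[N\,\mathbf 1_{\rm unstable}]\le28\,\ell q\sqrt{\varepsilon_K/\delta}+o(q).$$

Add the three contributions, and use (10) and $q\ge1/3$:
$$\limsup\frac{\mathbb E[A]}{\mathrm{OPT}}\le\max\Big\{\frac1{3/4-2\delta},\ \frac97\Big\}+6\delta+\frac{3K}{\ell}+28\sqrt{\varepsilon_K/\delta}.$$
Let $\ell\to\infty$, then $K\to\infty$, then $\delta\to0$. This gives $4/3$.

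If all sizes exceed $1/4$, the conclusion of Lemma 2(b) holds in every stable window, and $\beta>1/4$ by (2). Every window can then be treated as high, which gives $9/7$. ∎

## 5. What remains open

Theorem 1 determines the order of the waste, but its proof gives no useful value of $c$. It also does not decide the behaviour on $U\{j,k\}$ when $j/k$ tends to 0 or 1. Theorem 2 does not determine the random-order ratios. For Best Fit, the ratio now lies between $1.1558$ and $4/3$.
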